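\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{qst}[thm]{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}
\numberwithin{equation}{section}

\title[A sharp inequality for irregular surfaces]{Vanishing of pluricanonical
forms, sectional genus and a sharp inequality for irregular surfaces}
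\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a minimal complex surface of general type with irregularity $q\ge 3$
and with no irrational pencil of genus $>q/2$. We prove that
$K_X^2\ge 2(q-2)^2$, with equality exactly for products of two curves of the
same genus. The proof rests on a result valid in every dimension $n$: if $K_X$
is nef and big, then the expected order of vanishing of $K_X$ at a general point
is at least $q-n$.

As an application, we prove Fukuma's conjecture $K_XL\ge 2q-4$ for every nef and
big line bundle $L$ with $L^2\ge 2$ on a surface of non-negative Kodaira
dimension. This gives Fujita's conjecture on the sectional genus for all
quasi-polarized surfaces with $L^2\ge 2$.

\noindent{\em 2020 Mathematics Subject Classification:} 14J29, 14C20.
\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

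\section{Introduction}

A variety of general type with many holomorphic $1$-forms must have a large
canonical class, and one of the basic problems in the geography of irregular
varieties is to say how large. For surfaces the answer depends on the irrational
pencils. If $X$ is the product of a curve of genus $2$ and a curve of genus
$q-2$, then $K_X^2$ is linear in the irregularity $q$, while for the product of
two curves of the same genus, or for the symmetric square of a curve, it is
quadratic. Surfaces with a pencil of large genus are controlled by the theory of
fibrations. Much less is known about the others, and we refer to \cite{MP} for a
survey of the problem.

In this paper we relate the irregularity to a local invariant of the canonical
class. Let $X$ be a smooth projective variety of dimension $n$ with $K_X$ nef and
big, let $\sigma\colon X'\to X$ be the blow-up of a point $x$, and let $E$ be the
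exceptional divisor. The {\em expected order of vanishing} of $K_X$ at $x$ is
$$S(x):=\frac1{K_X^n}\int_0^\infty\vol(\sigma^*K_X-tE)\,dt .$$
Roughly speaking, the sections in a basis of $H^0(mK_X)$ adapted to $x$ vanish
there to order $mS(x)$ on average. This invariant is familiar from Diophantine
approximation and from K-stability (cf.\ \cite{McR}, \cite{BJ}). Our first result
is:

\begin{thm}\label{thm:S}
Let $X$ be a smooth projective variety of dimension $n\ge 2$ and irregularity
$q$, with $K_X$ nef and big. Then for general $x\in X$ one has
$$S(x)\ge q-n.$$
\end{thm}

Equality holds at a very general point of any product of curves of genus $\ge 2$
(Example \ref{ex:product}). To prove the theorem we let $x$ move along a curve
and, at the same time, we deform $mK_X$ to $mK_X+\eta(x)$, where
$\eta(x)\in\Pic^0(X)$ depends linearly on the Albanese image of $x$. The spaces
$H^0(mK_X+\eta(x))$ form a vector bundle on the curve. Its degree is a quadratic
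function of the speed of the deformation, while the filtration by order of
vanishing at $x$ bounds the degree from above by an affine function of the speed.
The best choice of speed gives the inequality (cf.\ Proposition \ref{prop:key}).

Both ingredients have classical counterparts for curves. The upper bound is a
form of the Wronskian argument behind the Pl\"ucker formula, used in families by
Arakelov \cite{Ar}, and the comparison of the Poincar\'e class with the diagonal
goes back to Weil and to Mumford's gap principle \cite{Mu}.
\medskip

Our main application is to minimal surfaces of general type. In the irregular
case Debarre \cite{De} proved that $K_X^2\ge 2p_g$. For surfaces of maximal
Albanese dimension one has the Severi inequality $K_X^2\ge 4\chi(\OO_X)$, proved
by Pardini \cite{Pa}, and Du, Ling and L\"u \cite{DLL} have recently shown that
$K_X^2\ge 4p_g-4$, apart from explicit exceptions. If there is no irrational
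pencil of genus $>1$, the Castelnuovo--de Franchis inequality $p_g\ge 2q-3$
holds, and it is strict for $q\ge 6$ by Du and Ling \cite{DL}. In that case these
results combine to give $K_X^2\ge 8q-12$. To the best of our knowledge, all the
lower bounds for $K_X^2$ in terms of $q$ in the literature on such surfaces are
linear. We show that the true order of growth is quadratic, and we find the sharp
bound:

\begin{thm}\label{thm:main}
Let $X$ be a minimal surface of general type with irregularity $q\ge 3$. If $X$
has no irrational pencil of genus $>q/2$, then:
\begin{enumerate}
\item[(i)] $K_X^2\ge 2(q-2)^2$;
\item[(ii)] $K_X^2=2(q-2)^2$ if and only if $X$ is the product of two curves of
genus $q/2$;
\item[(iii)] if $X$ has no irrational pencil of genus $>1$, then
$K_X^2\ge\frac{56}{25}(q-2)^2$.
\end{enumerate}
\end{thm}

For every $q\ge 5$, statement (i) becomes false if pencils of genus
$\lfloor q/2\rfloor+1$ are allowed (Example \ref{ex:threshold}). We do not claim
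that the constant in (iii) is optimal, but it cannot be replaced by any number
larger than $4$ (Example \ref{ex:symmetric}).
\medskip

Next we consider {\em quasi-polarized surfaces}, namely pairs $(X,L)$ where $X$
is a smooth projective surface and $L$ is a nef and big line bundle. The
sectional genus is $g(L):=1+\frac12(K_X+L)L$. Fujita \cite[p.~111]{Fj} raised, in
every dimension, the conjecture that $g(L)\ge q(X)$. For surfaces with
$\kappa(X)\ge 0$, Fukuma \cite[Conj.~$1'$]{Fk2} proposed the stronger inequality
$K_XL\ge 2q(X)-4$. He proved the first conjecture when $\kappa(X)\le 1$ or
$h^0(L)>0$ (\cite{Fk1}), and the second when $\kappa(X)=0,1$, when
$h^0(L)\ge 2$, and in part when $h^0(L)=1$ (\cite{Fk2}). Thus the main open case
is that of a line bundle without sections on a surface of general type. Theorem
\ref{thm:main} allows us to dispense with sections:

\begin{thm}\label{thm:genus}
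Let $(X,L)$ be a quasi-polarized surface with $\kappa(X)\ge 0$ and irregularity
$q$. Then:
\begin{enumerate}
\item[(i)] if $L^2\ge 2$, then $K_XL\ge 2q-4$;
\item[(ii)] if $L^2\ge 2$ and $X$ is of general type, then $K_XL=2q-4$ if and
only if the minimal model of $X$ is a product of two curves and $L$ is
numerically the pull-back of the sum of a fibre of each projection;
\item[(iii)] if $L^2=1$ and $X$ is of general type, then $g(L)>q/\sqrt2$.
\end{enumerate}
\end{thm}

Together with the case $\kappa(X)=-\infty$, contained in \cite{Fk1}, statement
(i) gives:

\begin{cor}
Every quasi-polarized surface $(X,L)$ with $L^2\ge 2$ satisfies $g(L)\ge q(X)$.
\end{cor}

We do not settle the two conjectures for $L^2=1$: in that case we only obtain the
weaker bound (iii).

Finally, Mendes Lopes, Pardini and Pirola \cite[\S1]{BN} ask about the existence,
on surfaces of general type, of curves $D$ with $D^2>0$ and $p_a(D)\le 2q-2$. In
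the absence of pencils of genus $>1$, we show that the self-intersection of such
an irreducible curve is at most $7$, whatever the value of $q$:

\begin{cor}\label{cor:curves}
Let $X$ be a surface of general type with irregularity $q$ and with no irrational
pencil of genus $>1$. If $D\subset X$ is an irreducible curve with $D^2\ge 8$,
then $p_a(D)\ge 2q+1$.
\end{cor}
\medskip

{\bf Notation and conventions:} Varieties are complex and projective, and
surfaces are smooth. We write $q(X):=h^1(\OO_X)$, $p_g(X):=h^0(K_X)$ and
$P_m:=h^0(mK_X)$. The ideal sheaf of a point $x$ is $\fm_x$, numerical
equivalence is denoted by $\equiv$, and $\pr_i$ is the $i$-th projection of a
product. ``General'' means outside a proper closed subset, and ``very general''
means outside a countable union of such subsets. For the volume of a divisor and
its basic properties we refer to \cite[\S\S2.2, 2.3]{La}.

\section{Preliminaries}

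We collect here the results from the literature on which the proofs depend,
together with two easy consequences.

\subsection{Irrational pencils}
A {\em pencil of genus $b$} on a surface $X$ is a surjective morphism
$f\colon X\to B$ with connected fibres onto a smooth curve of genus $b$. It is
{\em irrational} if $b>0$. Proofs of both parts of the following statement can be
found in \cite{Be}.

\begin{thm}[Arakelov, Beauville]\label{thm:AB}
Let $X$ be a minimal surface of general type and let $f\colon X\to B$ be a pencil
of genus $b\ge 0$, with general fibre $F$ of genus $h$ (so that $h\ge 2$). Then:
\begin{enumerate}
\item[(i)] $K_{X/B}:=K_X-f^*K_B$ is nef;
\item[(ii)] $q(X)\le b+h$, and equality implies $X\cong B\times F$.
\end{enumerate}
\end{thm}

\subsection{Seshadri constants and orders of vanishing}
Let $X$ be a smooth variety of dimension $n\ge 2$ with $K_X$ nef and big, and let
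$x$, $\sigma$, $E$ be as in the introduction. The {\em Seshadri constant}
$\eps(K_X,x)$ is the largest $t\ge 0$ such that $\sigma^*K_X-tE$ is nef. It takes
the same value at all very general points. We denote this value by $\eps(K_X)$,
and note that $\eps(K_X)^n\le K_X^n$. The next result is
\cite[Thm.~B and its corollary in \S5]{KSS}, which builds on the work of Ein and
Lazarsfeld \cite{EL}.

\begin{thm}[Knutsen--Syzdek--Szemberg]\label{thm:KSS}
Let $X$ be a minimal surface of general type. Then either
$\eps(K_X)^2\ge\frac78K_X^2$, or $X$ has a pencil whose general fibre $F$
satisfies $\eps(K_X)=K_XF$. In particular, $\eps(K_X)>0$.
\end{thm}

Going back to arbitrary dimension, we define the total order of vanishing of
$|mK_X|$ at $x$ as
$$w_m(x):=\sum_{k\ge 1}h^0(\OO_X(mK_X)\otimes\fm_x^k).$$
It is known that $w_m(x)/(mP_m)$ converges to $S(x)$ (cf.\ \cite{BJ}). We need
only the following weaker fact:

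\begin{lem}\label{lem:limit}
As $m\to\infty$ through the factorials $m=j!$, one has
$$\limsup\frac{w_m(x)}{mP_m}\le S(x).$$
\end{lem}
\begin{proof}
For $t>0$ set
$u_m(t):=h^0(\OO_X(mK_X)\otimes\fm_x^{\lceil mt\rceil})/P_m$, so that
$\int_0^\infty u_m(t)\,dt=w_m(x)/(mP_m)$. We have $0\le u_m\le 1$. If $H$ is very
ample, the multiplicity at $x$ of a divisor of $|mK_X|$ is at most
$mK_XH^{n-1}$, so $u_m(t)=0$ for $t>K_XH^{n-1}$.

Let $0<t'<t$ with $t'$ rational. For large $j$ the number $mt'$ is an integer,
and $P_m\sim K_X^nm^n/n!$. Hence, by the definition of the volume,
$$\limsup u_m(t)\le\vol(\sigma^*K_X-t'E)/K_X^n .$$
The volume is continuous, so we may let $t'\to t$. The statement follows from the
reverse Fatou lemma.
\end{proof}

\subsection{Semistability of the cotangent bundle}
Semistability is always meant in the sense of slopes. Recall that in
characteristic zero the symmetric powers of a semistable vector bundle on a
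smooth curve are semistable (\cite[\S6.4]{La}).

\begin{thm}[Enoki, Flenner]\label{thm:EF}
Let $Z$ be a normal variety of dimension $n\ge 2$.
\begin{enumerate}
\item[(i)] If $Z$ has canonical singularities and $K_Z$ is ample, then the
tangent sheaf $T_Z$ is semistable with respect to $K_Z$.
\item[(ii)] If $H$ is very ample and $r\gg 0$, then the restriction of an
$H$-semistable torsion free sheaf to the intersection of $n-1$ general divisors
of $|rH|$ is semistable.
\end{enumerate}
\end{thm}

Statement (i) is proved in \cite{En} (see also \cite[Thm.~A]{Gu}), and (ii) is
the version of the Mehta--Ramanathan theorem given in \cite{Fl}.

\begin{cor}\label{cor:curve}
Let $X$ be a smooth variety of dimension $n\ge 2$ with $K_X$ nef and big. There
is an integer $r>0$ such that $|rK_X|$ defines a birational morphism and a
general point of $X$ lies on a smooth irreducible curve $C$ with the following
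properties: $C$ is the complete intersection of $n-1$ divisors of $|rK_X|$, and
$\Omega^1_X|_C$ is semistable.
\end{cor}
\begin{proof}
By the base point free theorem there is a birational morphism
$\gamma\colon X\to Z$ onto the canonical model. The variety $Z$ has canonical
singularities, $K_Z$ is ample and $K_X=\gamma^*K_Z$. Since $Z$ is normal,
$\gamma$ is an isomorphism over an open set $U\subseteq Z$ whose complement has
codimension $\ge 2$. For $r$ large and divisible, $n-1$ general divisors of
$|rK_Z|$ meet in a smooth irreducible curve contained in $U$, on which $T_Z$ is
semistable by Theorem \ref{thm:EF}. These curves cover a dense open subset of
$Z$, and their preimages in $X$ have the required properties.
\end{proof}

\section{Proof of Theorem \ref{thm:S}}

In this section $X$ is as in Theorem \ref{thm:S} and $C\subset X$ is a curve as
in Corollary \ref{cor:curve}. We write
$$d:=K_X^n,\qquad c:=r^{n-1}.$$
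The cohomology class of $C$ is $cK_X^{n-1}$, so $K_XC=cd$ and $\Omega^1_X|_C$ has
slope $cd/n$. The theorem is the limit form of the following estimate.

\begin{prop}\label{prop:key}
Let $x\in C$. There exist an integer $m_0>0$ and a constant $A$ such that for
every multiple $m\ge 2$ of $m_0$ one has
$$w_m(x)\ge(q-n)\,mP_m-Am^n.$$
\end{prop}

\begin{proof}[Proof of Thm.~\ref{thm:S}, assuming Prop.~\ref{prop:key}]
By Corollary \ref{cor:curve}, the proposition applies to a general point
$x\in X$. Divide the inequality by $mP_m$, which grows like $m^{n+1}$, let $m$
tend to infinity through the factorials, and apply Lemma \ref{lem:limit}.
\end{proof}

The proof of Proposition \ref{prop:key} requires three lemmas. We denote by
$\Gamma\subset C\times X$ the graph of the inclusion $C\hookrightarrow X$, and we
identify $\Gamma$ with $C$. The first lemma provides the direction in which we
deform $mK_X$, and it is the only place where the irregularity enters.

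\begin{lem}\label{lem:class}
There is a class
$\pi\in H^1(C,\Q)\otimes H^1(X,\Q)\subset H^2(C\times X,\Q)$ of type $(1,1)$ such
that
$$\int_\Gamma\pi=2cq,\qquad
\int_{C\times X}\pi^2\cdot\pr_2^*K_X^{n-1}=-2cq .$$
\end{lem}
\begin{proof}
Consider the alternating form on $H^1(X,\Q)$ given by
$$\phi(\alpha,\beta):=\int_X\alpha\,\beta\,K_X^{n-1}
=\frac1c\int_C\alpha\,\beta .$$
The subspaces $H^{1,0}$ and $H^{0,1}$ are isotropic for its complexification. Let
$\alpha\ne 0$ be a holomorphic $1$-form. Since $|rK_X|$ defines a birational
morphism, $\alpha$ does not restrict to zero on a general complete intersection
$C'$ of $n-1$ divisors of $|rK_X|$. The curves $C$ and $C'$ are homologous, so
$$\sqrt{-1}\,\phi(\alpha,\bar\alpha)
=\frac1c\int_{C'}\sqrt{-1}\,\alpha\wedge\bar\alpha>0.$$
Hence $\phi$ is non degenerate.

Choose a basis $e_1,\dots,e_q,f_1,\dots,f_q$ of $H^1(X,\Q)$ with
$\phi(e_i,f_j)=\delta_{ij}$ and $\phi(e_i,e_j)=\phi(f_i,f_j)=0$, and set
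$$\tilde\pi:=\sum_{i=1}^q(e_i\otimes f_i-f_i\otimes e_i)\in H^2(X\times X,\Q).$$
This tensor is invariant under the symplectic group, so it is given by the same
formula in any symplectic basis of $H^1(X,\C)$. Taking one with $e_i\in H^{1,0}$
and $f_i\in H^{0,1}$, we see that $\tilde\pi$ has type $(1,1)$. Let $\pi$ be its
restriction to $C\times X$.

The restriction of $\tilde\pi$ to the diagonal is $2\sum e_if_i$, and this gives
the first formula. For classes of degree $1$ one has
$(\alpha\otimes\beta)(\alpha'\otimes\beta')=-\alpha\alpha'\otimes\beta\beta'$,
hence
$$\tilde\pi^2=\sum_{i,j}\big(e_if_j\otimes f_ie_j+f_ie_j\otimes e_if_j
-e_ie_j\otimes f_if_j-f_if_j\otimes e_ie_j\big).$$
To compute the second integral we apply $c\phi$ to the first factor and $\phi$ to
the second. Each of the first two terms contributes $-c\delta_{ij}$, and the
other two contribute $0$.
\end{proof}

Now fix $x\in C$ and a line bundle $\cN$ on $C\times X$ whose restriction to
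$\{x\}\times X$ is trivial. Then the restriction $\cN_y$ to $\{y\}\times X$
belongs to $\Pic^0(X)$ for every $y\in C$. For $m\ge 2$ set
$$\cM:=\cN\otimes\pr_2^*\OO_X(mK_X),\qquad \cE:=\pr_{1*}\cM .$$
By Kawamata--Viehweg vanishing, $H^i(mK_X+\cN_y)=0$ for $i>0$ and for every $y$.
Therefore the higher direct images of $\cM$ vanish, and $\cE$ is a vector bundle
of rank $P_m$ with fibre $H^0(mK_X+\cN_y)$ at $y$. We first compute its degree,
and then we bound it from above.

\begin{lem}\label{lem:degree}
If $c_1(\cN)=-s\pi$ in $H^2(C\times X,\Q)$, with $s\in\Q$, then
$$\deg\cE=-s^2\left(\frac{cq}{(n-1)!}\,m^{n-1}+R(m)\right),$$
where $R$ is a polynomial of degree $\le n-2$ that does not depend on $\cN$ or
$s$.
\end{lem}
\begin{proof}
The Grothendieck--Riemann--Roch theorem for $\pr_1$ gives
$$\deg\cE=\int_{C\times X}e^{-s\pi}\cdot
\pr_2^*\big(e^{mK_X}\operatorname{td}(X)\big).$$
The class $\pi^k$ lies in $H^k(C)\otimes H^k(X)$, so only the term $s^2\pi^2/2$
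of $e^{-s\pi}$ contributes. It is paired with the component of
$e^{mK_X}\operatorname{td}(X)$ in $H^{2n-2}(X)$, which is
$m^{n-1}K_X^{n-1}/(n-1)!$ plus terms of lower degree in $m$. We conclude by Lemma
\ref{lem:class}.
\end{proof}

\begin{lem}\label{lem:wronskian}
One has
$$\deg\cE\le P_m\deg(\cM|_\Gamma)+\frac{cd}{n}\,w_m(x).$$
\end{lem}
\begin{proof}
Let $\cI$ be the ideal sheaf of $\Gamma$. The conormal bundle of $\Gamma$ is
$\Omega^1_X|_C$, so $\cI^k/\cI^{k+1}\cong\Sym^k(\Omega^1_X|_C)$. In particular
the subscheme defined by $\cI^k$ is finite and flat over $C$, and
$\cJ_k:=\pr_{1*}(\cM/\cI^k\cM)$ is a vector bundle whose fibre at $y$ is
$\OO_X(mK_X)\otimes\cN_y\otimes\OO_X/\fm_y^k$.

Let $\cF^k$ be the kernel of the evaluation map $\cE\to\cJ_k$, so that
$\cE=\cF^0\supseteq\cF^1\supseteq\cdots$. The rank of a map of vector bundles at
a point is at most its generic rank. Since $\cN_x$ is trivial, this gives
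\begin{equation}\label{eq:rank}
\rk\cF^k\le h^0(\OO_X(mK_X)\otimes\fm_x^k).
\end{equation}
In particular $\cF^k=0$ for $k\gg 0$. By construction there are injections of
sheaves
$$\cF^k/\cF^{k+1}\hookrightarrow\ker(\cJ_{k+1}\to\cJ_k)
\cong\cM|_\Gamma\otimes\Sym^k(\Omega^1_X|_C).$$
The bundle on the right is semistable of slope $\deg(\cM|_\Gamma)+kcd/n$. Writing
$r_k$ for the rank of $\cF^k/\cF^{k+1}$, we obtain
$$\deg\cE=\sum_{k\ge 0}\deg(\cF^k/\cF^{k+1})
\le\sum_{k\ge 0}r_k\left(\deg(\cM|_\Gamma)+\frac{kcd}{n}\right).$$
Finally $\sum r_k=P_m$, and $\sum kr_k=\sum_{k\ge 1}\rk\cF^k\le w_m(x)$ by
\eqref{eq:rank}.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop:key}]
By the Lefschetz theorem on $(1,1)$-classes, there are an integer $m_0>0$ and a
line bundle $\cN_0$ on $C\times X$ with rational class $-\frac{m_0d}{n}\pi$. The
restriction $\eta$ of $\cN_0$ to $\{x\}\times X$ has zero rational class.
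Replacing $\cN_0$ by $\cN_0\otimes\pr_2^*\eta^{-1}$, we may assume that $\eta$ is
trivial.

Given a multiple $m\ge 2$ of $m_0$, we take $\cN:=\cN_0^{\otimes m/m_0}$, so that
$s=md/n$. Since $P_m=dm^n/n!+O(m^{n-1})$, Lemma \ref{lem:degree} gives
$$\deg\cE=-\frac{cq\,d^2}{n^2(n-1)!}\,m^{n+1}+O(m^n)
=-\frac{cd}{n}\,q\,mP_m+O(m^n).$$
On the other hand, by Lemma \ref{lem:class},
$$\deg(\cM|_\Gamma)=mcd-2scq=\frac{cd}{n}\,(n-2q)\,m .$$
Substituting in Lemma \ref{lem:wronskian} and dividing by $cd/n$, we get
$$-q\,mP_m+O(m^n)\le(n-2q)\,mP_m+w_m(x),$$
as required.
\end{proof}

\section{Irregular surfaces}

\subsection{Proof of Theorem \ref{thm:main}}
Let $X$ be a minimal surface of general type, and write $d:=K_X^2$ and
$\eps:=\eps(K_X)$. In order to use Theorem \ref{thm:S} we need an upper bound for
$S(x)$. The one below comes from the index theorem. Estimates of this type are
standard in K-stability (cf.\ \cite{AZ}), and we include the short proof.

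\begin{lem}\label{lem:upper}
For very general $x\in X$ one has
$S(x)\le\frac13\left(\eps+\frac d\eps\right)$.
\end{lem}
\begin{proof}
Set $D_t:=\sigma^*K_X-tE$ and fix $0<s<\eps$. For $0\le t\le s$ the class $D_t$
is nef, hence $\vol(D_t)=d-t^2$. Moreover $D_s^2=d-s^2>0$.

Let $t>s$ be a rational number such that $D_t$ is big, and let $P$ be the
positive part of its Zariski decomposition, so that $\vol(D_t)=P^2$. Since $D_s$
is nef and big, we have $0<PD_s\le D_tD_s=d-st$. Thus $t<d/s$, and the index
theorem gives
$$\vol(D_t)\le\frac{(PD_s)^2}{D_s^2}\le\frac{(d-st)^2}{d-s^2}.$$
By the continuity of the volume, the last expression bounds $\vol(D_t)$ for all
real $t\in[s,d/s]$, and $\vol(D_t)=0$ for $t\ge d/s$. Therefore
\begin{align*}
d\,S(x)&\le\int_0^s(d-t^2)\,dt+\int_s^{d/s}\frac{(d-st)^2}{d-s^2}\,dt\\
&=ds-\frac{s^3}{3}+\frac{(d-s^2)^2}{3s}=\frac d3\left(s+\frac ds\right).
\end{align*}
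Now let $s\to\eps$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:main}]
Set $\lambda:=\eps^2/d\in(0,1]$. Theorem \ref{thm:S} and Lemma \ref{lem:upper},
applied at a very general point, give $0<3(q-2)\le\eps+d/\eps$. Squaring, we
obtain
\begin{equation}\label{eq:lambda}
d\ge\psi(\lambda)\,(q-2)^2,\qquad\text{where }\
\psi(\lambda):=\frac{9\lambda}{(1+\lambda)^2}.
\end{equation}
The function $\psi$ is strictly increasing on $(0,1]$, with $\psi(1/2)=2$ and
$\psi(7/8)=56/25$.

If $\lambda<7/8$, then by Theorem \ref{thm:KSS} there is a pencil
$f\colon X\to B$ with general fibre $F$ such that $\eps=K_XF$. Let $b$ and $h$ be
the genera of $B$ and $F$. By adjunction and Theorem \ref{thm:AB} (ii),
\begin{equation}\label{eq:eps}
\eps=2h-2\ge 2(q-b-1).
\end{equation}

(i) If $\lambda>1/2$, then $d>2(q-2)^2$ by \eqref{eq:lambda}. If
$\lambda\le 1/2$, then \eqref{eq:eps} applies, and $b\le q/2$ by assumption.
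Hence $\eps\ge q-2$ and
\begin{equation}\label{eq:small}
d\ge 2\eps^2\ge 2(q-2)^2 .
\end{equation}

(ii) Assume that $d=2(q-2)^2$. By the proof of (i) we have $\lambda\le 1/2$, and
both inequalities in \eqref{eq:small} are equalities. So $\eps=q-2$, that is,
$h=q/2$. From $q\le b+h$ and $b\le q/2$ we get $b=q/2$ and $q=b+h$. Hence
$X\cong B\times F$ by Theorem \ref{thm:AB} (ii). Conversely, the product of two
curves of genus $q/2$ has $d=8(q/2-1)^2=2(q-2)^2$.
\smallskip

(iii) If $\lambda\ge 7/8$, the claim follows from \eqref{eq:lambda}. Otherwise
\eqref{eq:eps} applies with $b\le 1$, and $d\ge\eps^2\ge 4(q-2)^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:genus}}
If $\kappa(X)=0$ or $1$, the inequality $K_XL\ge 2q-4$ is
\cite[Main Thm.~1]{Fk2}. So let $X$ be of general type, let
$\rho\colon X\to X_0$ be the morphism onto the minimal model, and set
$K:=\rho^*K_{X_0}$. Since $K_X-K$ is effective and $L$ is nef, the index theorem
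gives
\begin{equation}\label{eq:index}
K_XL\ge KL\ge\sqrt{K_{X_0}^2\,L^2}>0 .
\end{equation}
When Theorem \ref{thm:main} does not apply to $X_0$, we use the following
estimate instead.

\begin{lem}\label{lem:pencil}
Let $f\colon X_0\to B$ be a pencil of genus $b$ with general fibre of genus $h$,
let $F$ be the pull-back to $X$ of a fibre, and set $\ell:=LF$. Then $\ell\ge 1$
and
$$K_XL\ge 2(b-1)\ell+(h-1)\frac{L^2}{\ell}.$$
\end{lem}
\begin{proof}
The class $F$ is nef and nonzero and $F^2=0$, so by the index theorem every class
orthogonal to $F$ has self-intersection $\le 0$. In particular $\ell>0$.

The divisor $N:=\rho^*K_{X_0/B}$ is nef by Theorem \ref{thm:AB} (i), and
$NF=2h-2$. Hence $\ell N-(2h-2)L$ is orthogonal to $F$, and
$$2\ell(2h-2)\,NL\ge\ell^2N^2+(2h-2)^2L^2\ge(2h-2)^2L^2 .$$
So $NL\ge(h-1)L^2/\ell$. Since $K\equiv N+(2b-2)F$ and $K_XL\ge KL$, the lemma
follows.
\end{proof}

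\begin{proof}[Conclusion of the proof of Thm.~\ref{thm:genus}]
If $q\le 2$, then \eqref{eq:index} gives $K_XL>2q-4$ and $g(L)\ge 2$, and $X_0$
is not a product of curves. So we may assume $q\ge 3$, and we distinguish three
cases.
\begin{itemize}
\item[(a)] $X_0$ has no pencil of genus $>q/2$. By Theorem \ref{thm:main} (i) and
\eqref{eq:index}, we have $K_XL\ge(q-2)\sqrt{2L^2}$.
\item[(b)] $X_0$ has a pencil of genus $b>q/2$ with $\ell=1$. By Lemma
\ref{lem:pencil}, we have $K_XL\ge 2(b-1)+(h-1)L^2$, where $h\ge 2$ and
$b+h\ge q$.
\item[(c)] $X_0$ has a pencil of genus $b>q/2$ with $\ell\ge 2$. By Lemma
\ref{lem:pencil}, we have $K_XL\ge 4(b-1)\ge 2q-2$.
\end{itemize}

(i) If $L^2\ge 2$, each of the three estimates implies $K_XL\ge 2q-4$.
\smallskip

(ii) Assume that $L^2\ge 2$ and $K_XL=2q-4$. Case (c) cannot occur. In case (a)
we must have $L^2=2$ and $K_{X_0}^2=2(q-2)^2$, and in case (b) we must have
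$L^2=2$ and $q=b+h$. By Theorem \ref{thm:main} (ii) and Theorem \ref{thm:AB} (ii)
respectively, $X_0=C_1\times C_2$, where $C_i$ is a curve of genus $g_i\ge 2$ and
$g_1+g_2=q$.

Let $F_i$ be the pull-back to $X$ of a fibre of $X_0\to C_i$. Then
$$2q-4\ge KL=(2g_1-2)LF_1+(2g_2-2)LF_2 ,$$
which forces $LF_1=LF_2=1$. Hence $L(F_1+F_2)=L^2=(F_1+F_2)^2=2$, and
$L\equiv F_1+F_2$ by the index theorem. Conversely, $K_X(F_1+F_2)=2q-4$ by
adjunction.
\smallskip

(iii) Here $2g(L)=K_XL+3$. In case (a) we get
$2g(L)\ge\sqrt2\,(q-2)+3>\sqrt2\,q$. In case (b) we get
$2g(L)\ge 2b+h\ge q+b>3q/2$, and in case (c) we get $2g(L)\ge 2q+1$.
\end{proof}

\begin{proof}[Proof of Cor.~\ref{cor:curves}]
The divisor $D$ is nef and big. We claim that $K_XD\ge 4(q-2)$. For $q\le 2$ this
is clear from \eqref{eq:index}. For $q\ge 3$ it follows from \eqref{eq:index} and
Theorem \ref{thm:main} (iii), since $8\cdot\frac{56}{25}>16$. Hence
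$2p_a(D)-2=K_XD+D^2\ge 4q$.
\end{proof}

\section{Examples and open questions}

The following examples show that Theorem \ref{thm:S} is sharp in every dimension,
that Theorem \ref{thm:main} (i) is sharp both in its conclusion and in its
hypothesis, and that Theorem \ref{thm:main} (iii) has the right order of growth.

\begin{ex}\label{ex:product}
\underline{Varieties with $S(x)=q-n$.}\\
Let $X=C_1\times\dots\times C_n$, with $C_i$ of genus $g_i\ge 2$, and let
$x=(x_1,\dots,x_n)$ be very general. For $m\ge 2$ the space $H^0(mK_{C_i})$ has a
basis whose elements vanish at $x_i$ to the orders
$0,1,\dots,(2m-1)(g_i-1)-1$. The products of these sections form a basis of
$H^0(mK_X)$, and their leading terms at $x$ are distinct monomials. Hence
$\vol(\sigma^*K_X-tE)/n!$ is the Euclidean volume of the part of the box
$\prod[0,2g_i-2]$ where the sum of the coordinates is $\ge t$. It follows that
$S(x)$ is the mean value of this sum on the box, namely
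$S(x)=\sum(g_i-1)=q-n$.
\end{ex}

\begin{ex}\label{ex:threshold}
\underline{Products of two curves.}\\
Let $X=C_1\times C_2$, where the factors have genera $b\ge q-b\ge 2$. A morphism
from $X$ to a curve of genus $>b$ is constant on the fibres of both projections,
hence constant. So $b$ is the largest genus of a pencil of $X$. We have
$$K_X^2=8(b-1)(q-b-1)=2(q-2)^2-2(2b-q)^2 .$$
For $b=q/2$ the surface satisfies the assumptions of Theorem \ref{thm:main}, so
the bound (i) is attained for every even $q\ge 4$. For $b>q/2$ the bound fails,
and the value $b=\lfloor q/2\rfloor+1$ occurs for every $q\ge 5$.
\end{ex}

\begin{ex}\label{ex:symmetric}
\underline{Surfaces without irrational pencils of genus $>1$.}\\
The symmetric square $X$ of a curve $C$ of genus $q\ge 3$ is a minimal surface of
general type with irregularity $q$ and $K_X^2=(q-1)(4q-9)$, and it has no
irrational pencil of genus $>1$ (cf.\ \cite[\S2.4]{MP}). The ratio
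$K_X^2/(q-2)^2$ tends to $4$ as $q\to\infty$. The curve
$L:=\{p+y\mid y\in C\}$, where $p\in C$ is fixed, satisfies $L^2=1$ and $g(L)=q$.
So Fujita's inequality, if true for $L^2=1$, is sharp there as well.

The general Schoen surface has no irrational pencil of genus $>1$, and it has
$q=4$ and $K_X^2=16=4(q-2)^2$ (cf.\ \cite{CMR}).
\end{ex}

Two problems are left open by our methods.

\begin{qst}
Does every minimal surface of general type with $q\ge 3$ and with no irrational
pencil of genus $>1$ satisfy $K_X^2\ge 4(q-2)^2$? By \eqref{eq:index}, and since
$K_XL+L^2$ is even, a positive answer would give the conjectures of Fukuma and
Fujita for these surfaces also when $L^2=1$.
\end{qst}

\begin{qst}
Let $X$ be as in Theorem \ref{thm:S}, with $q>n\ge 3$. Assume that, for every
subvariety $Z$ through a very general point, the Albanese image of $Z$ spans a
translate of an abelian subvariety of dimension $\ge q\dim Z/n$. Is it true that
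$K_X^n\ge n!\,(2q/n-2)^n$? The right hand side is the canonical volume of a
product of $n$ curves of genus $q/n$.
\end{qst}

\end{document}
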